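\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Zm}{\mathbb{Z}}
\newcommand{\Tm}{\mathbb{T}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}

\def\leq{\leqslant}
\def\geq{\geqslant}

\title{The time of Arnold diffusion in typical analytic\\ \textit{a priori} stable Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

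\noindent\textbf{Abstract:} We consider real analytic perturbations of size $\e^2$ of a quasi-convex integrable Hamiltonian with $n\geq3$ degrees of freedom. For almost every perturbation and for all small $\e$, we find an orbit whose actions change by an amount independent of $\e$ in a time at most $\exp(C\e^{-1/(n-2)})$. The Nekhoroshev exponent $1/(2(n-2))$, known to be optimal through special examples, is thus the exact stability exponent of almost every system.

\begin{center}------\end{center}

We are interested in the time needed by the actions to move in the real analytic system
\begin{equation}\tag{$H$}\label{H}
H(Q,P)=h(P)+\e^2G(Q,P),\qquad (Q,P)\in\Tm^n\times\mathbb B,\quad n\geq3,
\end{equation}
where $\Tm=\Rm/\Zm$ and $\mathbb B\subset\Rm^n$ is a closed ball. The size of the perturbation is written as a square because $\e$ is the natural scale near a resonance. We assume:

\begin{hyp}\label{qc}
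The function $h$ is quasi-convex: it has no critical point in $\mathbb B$, and its Hessian is positive definite on the kernel of $dh$.
\end{hyp}

Time-periodic perturbations of a convex Hamiltonian on $\Tm^{n-1}\times\Rm^{n-1}$ take this form in the extended phase space.

Given a small $\varrho>0$, let $\mT_\varrho(\e)$ be the shortest time in which an orbit changes its actions by $\varrho$, among orbits starting in the ball concentric with $\mathbb B$ and of half its radius. Nekhoroshev \cite{Ne} proved that $\log\mT_\varrho(\e)$ is at least of order $(\e^2)^{-a}$ for some $a>0$. One can take $a=1/(2n)$ by \cite{LN,Po}, $a=1/(2(n-1))$ by \cite{BM}, and any $a<1/(2(n-2))$ by a theorem of J.~Zhang and K.~Zhang \cite{ZZ}. No better estimate holds uniformly over all perturbations. This is shown by the examples of Bessi \cite{Be1,Be2} and K.~Zhang \cite{Z}, see also \cite{MS,LM}. These examples are designed so that the splitting of separatrices can be computed, and they leave open the value of $\mT_\varrho$ for an ordinary perturbation $G$, fixed independently of $\e$.

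We answer this question for almost every $G$. Fix $\sigma>0$ and consider the random analytic potential
$$
V(Q)=\sum_k e^{-\sigma|k|}\big(v_k\cos 2\pi k\cdot Q+v_k'\sin2\pi k\cdot Q\big).
$$
The sum contains one $k$ from each pair $\pm k\in\Zm^n\setminus\{0\}$, and the $v_k,v_k'$ are independent and uniformly distributed in $[-1,1]$.

\begin{thm}\label{main}
Let $h$ and $f(Q,P)$ be real analytic, with $h$ satisfying Hypothesis \ref{qc}. Let $O\subset\mathbb B$ be an open set and let $E\in h(O)$. For almost every $V$, there exist an arc $\Gamma\subset O\cap\{h=E\}$ with distinct ends $P^-,P^+$ and positive constants $C,\e_0$ with the following property. For every $\e\in\,]0,\e_0[$, the system (\ref{H}) with $G=f+V$ has an orbit $(Q,P):[0,\mT]\to\Tm^n\times O$ of energy $E$, whose actions remain within $C\e$ of $\Gamma$, and such that
$$
|P(0)-P^-|\leq C\e,\qquad|P(\mT)-P^+|\leq C\e,\qquad \mT\leq\exp\big(C\e^{-1/(n-2)}\big).
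$$
\end{thm}

\begin{cor}\label{exponent}
Let $h$ and $f$ be as above. For almost every $V$, and for all small enough $\varrho>0$, the system (\ref{H}) with $G=f+V$ satisfies
$$
\lim_{\e\to0}\frac{\log\log\mT_\varrho(\e)}{\log(1/\e^2)}=\frac1{2(n-2)}.
$$
\end{cor}

Since $f$ and $\sigma$ are arbitrary, these properties are prevalent, in the sense of \cite{HSY}, among analytic perturbations of any given width. They are also prevalent among potentials.

What is new here is the bound on the time. Bernard \cite{B10} showed that a resonance carries a normally hyperbolic cylinder whose length does not depend on $\e$, and proposed to use it to obtain a drift independent of $\e$. This was done in \cite{BKZ}, and diffusion between prescribed regions was obtained in \cite{KZ,Ch,Ma,CX}. These theorems concern cusp-residual sets of smooth perturbations. They end with a perturbation of uncontrolled size, and give no estimate of the time. Cheng and Xue \cite{CX} ask for an effective proof, not based on twist maps, in which diffusion gets faster as $n$ grows; Theorem \ref{main} provides one along a single resonance. When hyperbolicity is present from the start, the generic speed was found by Treschev \cite{Tr}, and analytic genericity was studied in \cite{GT,CL}. For typical perturbations of a quasi-convex integrable system, I know of no earlier upper bound on the diffusion time, in any class of regularity.

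The orbits we build travel near the cylinder of \cite{B10} associated to a resonance of multiplicity one. We use only its normal hyperbolicity, and we prove the estimates we need. The argument has three parts. First, a quantitative form of the variational method of Mather \cite{M93} and Bernard \cite{B08} gives diffusion with a time bound, unless some almost minimizing homoclinic excursion can slide continuously. Second, the dynamics near the cylinder is integrable up to an error much smaller than the expected splitting. This allows us to give common endpoints to a part of any sliding family, and replaces the regularity of barrier functions used by Cheng and Yan \cite{CY}. Third, a convexity argument, which goes back to Ma\~n\'e \cite{Mn} and to Bernard and Contreras \cite{BC}, shows that such a family with common endpoints is very unlikely. The exponent comes from this last step: harmonics of order $\e^{-1/(n-2)}$ suffice to tell two excursions apart.

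Let us point out what is not proved. The length of $\Gamma$ depends on the perturbation, as in \cite{BKZ}. Our orbits cross all the additional resonances which meet $\Gamma$, but $\Gamma$ is chosen short enough to avoid the finitely many strong ones. Estimating the time of diffusion between prescribed distant regions would require a separate study of these.

\section{Averaging}\label{average}

We set $d=n-2$ and work near a point of $O\cap\{h=E\}$. After permuting the coordinates and changing signs, which does not affect the law of $V$, we can write $Q=(t,q)$ and $P=(p_t,p)$ with $\partial_{p_t}h>0$. The level $\{H=E\}$ is then locally a graph $p_t=-H_1(t,q,p)$, where
$$
H_1=h_1(p)+\e^2F\big(\e,t,q,p,V(t,q)\big),\qquad F|_{\e=0}=(f+V)/\partial_{p_t}h .
$$
Here $F$ is analytic in all its arguments and $h_1$ has positive definite Hessian. The orbits of $H$ on this level, parametrized by $t$, are the orbits of $H_1$. Since $t$ is comparable to the original time, it is enough to study $H_1$.

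Write $q=(q_1,x,\psi)\in\Rm\times\Rm\times\Rm^{d-1}$. We choose a point $p_*$ with $\partial h_1(p_*)=(j_0/b,\omega_x,\omega_\psi)$, where $j_0/b$ is an irreducible fraction, $(1,\omega_x,\omega_\psi)$ is non-resonant, and $\omega_\psi$ is badly approximable:
\begin{equation}\label{dio}
|j+k\cdot\omega_\psi|\geq C^{-1}|(j,k)|^{1-d},\qquad \dist(j\omega_\psi,\Zm^{d-1})\geq C^{-1}|j|^{-1/(d-1)}
\end{equation}
for all nonzero $(j,k)\in\Zm^d$, respectively $j\in\Zm$. These two conditions are equivalent and hold on a dense set, see \cite{Ca}. When $d=1$, there is no variable $\psi$ and the second condition is dropped.

We replace $q_1$ by $\theta=bq_1-j_0t$ through a linear canonical change of variables, and keep the same names for the other objects. The frequency is now $\omega_*=\partial h_1(p_*)=(0,\omega_x,\omega_\psi)$, and $H_1$ is periodic under a lattice $\mL\subset\Rm^n$ on which $t$ and $\theta$ take all integer values. The fast angles are $\varphi=(t,x,\psi)$, and their lattice is $\mL_0=\mL\cap\{\theta=0\}=b\Zm\times\Zm^{n-2}$.

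Let $Z(\theta)$ be the average of $F$ over $\varphi$ at $\e=0$, $p=p_*$. It is one-periodic, and its coefficients on $\cos2\pi\theta$ and $\sin2\pi\theta$ have a density and are independent of the others. By Sard's theorem, $Z$ is almost surely a Morse function. Moreover $\max Z$ is a convex function of these two coefficients, and the maximum point is unique wherever this function is differentiable. So $Z$ almost surely has a unique maximum, which is non-degenerate. Except in Section \ref{random}, we fix such a $V$ and translate $\theta$ to put the maximum at $0$.

We modify $H_1$ away from $p_*$, by cutting off $F$ and extending $h_1$ to a function whose Hessian lies between two positive constants. Let $L$ be the associated Lagrangian and $\alpha$ be Mather's function. For a class $c\in\Rm^{n-1}$, we normalize the action of a curve by
$$
\mA(\gamma)=\frac1\e\int L(t,\gamma,\dot\gamma)-c\cdot\dot\gamma+\alpha(c)\,dt .
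$$
We use the following standard facts, see \cite{M91,B02}. The function $\alpha$ is convex and $|\alpha-h_1|\leq C\e^2$. There is a continuous $\mL$-periodic function $w(t,q)$ such that the \textbf{excess} $\mA(\gamma)-w(\text{end})+w(\text{start})$ of every curve is non-negative. The excess vanishes on the orbits in the supports of the $c$-minimizing measures, which we call \textbf{Mather curves}. The rotation vectors of these measures form the subdifferential $\partial\alpha(c)$.

The equations $\partial_{p_\theta}h_1=0$, $\partial_{p_\psi}h_1=\omega_\psi$ define a curve through $p_*$, parametrized by $p_x$. The arc $\Gamma$ will be a small piece of it. For $p$ on this curve, consider the affine space tangent at $p$ to $\{c:\partial_{p_\theta}h_1(c)=0,\ c_x=p_x\}$. It is parametrized by $c_\psi$. We call $c$ \textbf{admissible} over $p$ if it minimizes $\alpha(c)-\omega_\psi\cdot c_\psi$ on this space. Comparing $\alpha$ with $h_1$, we get
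$$
|c-p|\leq C\e,\qquad \partial_{p_\theta}h_1(c)=O(\e^2).
$$
The admissible classes over a compact arc form a compact set with non-empty convex fibers, hence a connected set.

From now on $c$ is admissible, $o(1)$ denotes a quantity which tends to zero when $(\e,c)\to(0,p_*)$, and \emph{all statements are understood for $(\e,c)$ close enough to $(0,p_*)$}.

We introduce the slow time $\tau=\e t$, denote $d/d\tau$ by a prime, and set $p=c+\e I$, $p_t=-\alpha(c)+\e I_t$. The orbits of $H_1$ become the orbits of zero energy of
$$
\hat H=\e^{-2}(p_t+H_1).
$$
Let $J=(I_t,I_x,I_\psi)$, $\Omega=\e^{-1}\big(1,\partial_{p_x}h_1(c),\partial_{p_\psi}h_1(c)\big)$ and $B=\partial^2h_1(p_*)$.

\begin{lem}\label{aver}
There is a periodic function $\chi(t,q)=o(1)$ such that the translation of the momenta by $-d\chi$ transforms $\hat H$ into
$$
\mathrm{const}+\Omega\cdot J+\tfrac12BI\cdot I+Z(\theta)+o(1).
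$$
The estimates are uniform for bounded complex $I$ and for angles in a fixed complex strip.
\end{lem}

\begin{proof}
Before the translation, $\hat H$ has this form with $F_0=F|_{\e=0,p=p_*}$ in place of $Z$. Given $\beta>0$, truncate the Fourier series in $\varphi$ of $F_0-Z$ with an error less than $\beta$. For $c$ near $p_*$, the finitely many remaining harmonics satisfy $|k\cdot\Omega|\geq1/(C_\beta\e)$. So the truncated series equals $\Omega\cdot\partial_\varphi\chi$ with $|\chi|\leq C'_\beta\e$. It remains to let $\beta$ tend to zero slowly.
\end{proof}

The averaged Hamiltonian $\frac12BI\cdot I+Z(\theta)$ is the product of a pendulum and a free motion, as we see by subtracting a multiple of $\theta$ from $(x,\psi)$. By its \textbf{equilibria} we mean the points $\theta\in\Zm$, $I=0$, and by its \textbf{separatrices} the orbits joining consecutive equilibria. Near $\theta=0$ we diagonalize the pendulum, and obtain symplectic coordinates, still denoted $(\varphi,J)$ and completed by $(u,s)$, in which
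\begin{equation}\label{local}
\hat H=\mathrm{const}+\Omega\cdot J+\tfrac12B'J\cdot J+\lambda us+O_3(u,s)+o(1),\qquad\lambda>0.
\end{equation}
The form $B'$ does not involve $J_t$ and is positive definite in $(J_x,J_\psi)$.

A \textbf{$\beta$-orbit} of a vector field $X$ is a Lipschitz curve $z$ such that $|z'-X(z)|\leq\beta$. The next lemma produces competitors for the action from such curves.

\begin{lem}\label{action}
Let $z$ be a $\beta$-orbit of $\hat H$ with $\beta\leq1$ and bounded $I$, defined on an interval of length $S$. Its projection to the variables $(t,q)$ is the graph of a curve $\gamma$, and
$$
\Big|\mA(\gamma)-\int_zI_t\,dt+I\,dq\Big|\leq CS\big(\beta^2+\sup_z|\hat H|\big).
$$
\end{lem}

\begin{proof}
We have $t'=1/\e+O(\beta)$ and $q'=\partial_pH_1/\e+O(\beta)$, hence $\dot\gamma=\partial_pH_1+O(\e\beta)$. Therefore $L=p\cdot\dot\gamma-H_1+O(\e^2\beta^2)$, which reads $L-c\cdot\dot\gamma+\alpha(c)=\e(I\cdot\dot\gamma+I_t)-\e^2\hat H+O(\e^2\beta^2)$.
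\end{proof}

\section{Almost minimizing curves}\label{mini}

Our construction depends on two integers $A,A'$, which are chosen in Section \ref{final}. We set
$$
K=\lceil A\e^{-1/d}\rceil,\quad\mu=e^{-A'K},\quad\eta=\mu^{101},\quad\kappa=\mu^{130},\quad T=\lceil C_1/\kappa\rceil,\quad T_1=\mu^{-21},
$$
where $C_1$ is a large constant. We write $X\lesssim Y$ for $X\leq\e^{-C}Y$. Such a factor is absorbed by any positive power of $\mu$.

Two points at consecutive integer times are joined by a unique extremal, which is minimizing. Its action $\mA$ is a smooth function of the two points, with second derivatives bounded by $C/\e$. A \textbf{configuration} is a continuous curve $\gamma:[j_-,j_+]\to\Rm^{n-1}$ made of such extremals, where $j_-<-T$ and $j_+>T$ are integers. Configurations form a disjoint union of Euclidean spaces. We view their endpoints in the torus $\Sigma=(\Zm\times\Rm^{n-1})/\mL$.

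Fix a continuous function $\Theta:\Rm\to[0,1]$ equal to $0$ on $[-1/8,1/8]$ and to $1$ outside $]-1/4,1/4[$. Given a continuous function $U$ on $\Sigma$, we define
\begin{align*}
\mJ(\gamma)&=U(j_-,\gamma(j_-))+\mA(\gamma)+\kappa|j_-+3T|+\kappa|j_+-3T|+\Pi(\gamma),\\
\Pi(\gamma)&=\kappa\sum_{-T\leq j\leq0}\Theta(\theta(j))+\kappa\sum_{0<j\leq T}\Theta(\theta(j)-1).
\end{align*}
The artificial term $\Pi$ forces one excursion from $\theta=0$ to $\theta=1$. Let $\bar U(z)$ be the minimum of $\mJ$ over the configurations ending at $z\in\Sigma$. It is a continuous function. The set
$$
\mM=\{\gamma:\mJ(\gamma)<\bar U(j_+,\gamma(j_+))+\eta\}
$$
is open, and invariant under integer translations of $(x,\psi)$. All estimates below are uniform in $U$.

\begin{lem}\label{shape}
Mather curves stay $o(1)$-close to an equilibrium. Each $\gamma\in\mM$ satisfies $|j_\pm\mp3T|<T$, and is the projection of a $\mu^{50}$-orbit of $\hat H$ with zero energy and bounded $I$. Moreover, for each $r>0$ there exists $S$ such that each $\gamma\in\mM$ has a crossing time $t_0\in[-T,T]$ for which $(\theta,I)$ is
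\begin{itemize}
\item $r$-close to $(0,0)$ on $[j_-+S/\e,\,t_0-S/\e]$, and $r$-close to $(1,0)$ on $[t_0+S/\e,\,j_+-S/\e]$,
\item $o(1)$-close, between these intervals, to the increasing separatrix with $\theta(t_0)=1/2$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\dot q=\partial h_1(c)+\e v$. The integrand of $\mA$ with respect to $d\tau$ lies between $|v|^2/C-C$ and $C|v|^2+C$. The linear flow of frequency $(1,\omega_x,\omega_\psi)$ is equidistributed modulo $\mL_0$. So, when $v$ and the slow duration are bounded,
$$
\mA(\gamma)=\int\tfrac12B^{-1}v\cdot v-Z(\theta)+\hat\alpha\;d\tau+o(1),\qquad\hat\alpha=\e^{-2}(\alpha(c)-h_1(c)).
$$
For the same reason, two points $Q,\tilde Q$ can be joined modulo $\mL_0$, with bounded $v$, in a slow time $|\theta-\tilde\theta|+o(1)$. Hence
$$
|w(Q)-w(\tilde Q)|\leq C\dist(\theta-\tilde\theta,\Zm)+o(1).
$$
An orbit of bounded excess thus has bounded action on all intervals. Since $I'$ is bounded, it has bounded $I$. The excess of a curve with $v=0$ and $\theta=o(1)$ is non-negative, and that of a long Mather curve is zero. It follows that $\hat\alpha=\max Z+o(1)$.

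Consider a sequence of orbits of bounded excess, with $(\e,c)\to(0,p_*)$, on slow intervals converging to a line or a half-line. By Lemma \ref{aver}, their components $(\theta\bmod1,I)$ converge along a subsequence to an orbit of the averaged system on which $\frac12B^{-1}v\cdot v+\max Z-Z$ is integrable. Such an orbit is an equilibrium or lies on a separatrix. A full separatrix contributes its action $E_0>0$ to the limit of the excess. This proves the claim on Mather curves.

Let now $\gamma\in\mM$. Moving one of its vertices changes $\Pi$ by at most $\kappa$, so the jumps of $I$ at integer times are $O(\sqrt{\eta/\e})$. We spread them over unit intervals and choose $I_t$ so that $\hat H=0$. This gives a $\mu^{50}$-orbit, and the previous arguments apply to it as soon as its excess is bounded.

We compare $\gamma$ with a curve having the same endpoints in $\Sigma$, which follows a Mather curve near $\theta=0$ from time $-3T$ to time $0$, and then a Mather curve near $\theta=1$ until time $3T$, with connections of bounded slow duration. Its action is bounded and its penalties are $O(\kappa/\e)$. So the excess and the penalties of $\gamma$ are bounded by a constant independent of $C_1$, and we take $C_1$ larger than this constant. Then $|j_\pm\mp3T|<T$, and $\theta$ passes from $1/4$ to $3/4$ during $[-T,T]$. We choose $t_0$ in such a passage. The limit around $t_0$ is the increasing separatrix.

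If the last assertion fails, there is a sequence for which a second full separatrix appears, at a slow distance tending to infinity from $j_-$, $t_0$ and $j_+$. Along a subsequence, the initial and final parts converge to half-orbits asymptotic to equilibria. For any $\beta>0$, we can therefore cut off initial and final parts of bounded slow duration so that the remaining middle part has both ends $\beta$-close to $\{\theta\in\Zm\}$. Its action is at least $2E_0-C\beta+o(1)$. Keep the two outer parts, translated by elements of $\mL$, and join them by Mather curves and by one separatrix at time $0$. The new middle part has action at most $E_0+C\beta+o(1)$, and the penalties are $o(1)$. This contradicts $\gamma\in\mM$.
\end{proof}

Given $\gamma_0\in\mM$, let $t_1<t_2$ be the times near $t_0$ at which $\theta=1/4$ and $\theta=3/4$, and set
$$
Y(\gamma)=\big(\gamma(t_1)-\gamma_0(t_1),\,\gamma(t_2)-\gamma_0(t_2)\big).
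$$
We say that $\mM$ is \textbf{pinned} if, for each $\gamma_0\in\mM$, we have $|Y|\leq\e^2$ on the connected component of $\gamma_0$. Let $\mG(c,U)$ be the set of points $(z,c+\e\,dg(z))$, where $g$ is a $C^1$ function touching $U$ from below at $z\in\Sigma$. The following lemma is a version with time estimates of the forcing of pseudographs of \cite{B08}.

\begin{lem}\label{force}
If $\mM$ is pinned and $|\tilde c-c|\leq\mu^{240}$, there is a continuous function $\tilde U$ on $\Sigma$ such that each point of $\mG(\tilde c,\tilde U)$ is reached in time at most $8T$ by an orbit of $H_1$ which starts on $\mG(c,U)$ and satisfies $|p-c|\leq C\e$.
\end{lem}

\begin{proof}
On a component $\mC$ of $\mM$, the times $j_\pm$ are constant, $t_0$ varies by $O(1/\e)$, and $\gamma(j_+)\in\Rm^{n-1}$ varies by $O(T)$. By Lemma \ref{shape}, $\Pi=\kappa|t_0|+O(\kappa/\e)$. Integer translations of $(x,\psi)$ act freely on the set of components, so we can choose base points $\gamma_\mC\in\mC$ equivariantly. Define on each $\mC$
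$$
\tilde\mJ(\gamma)=\mJ(\gamma)-\Pi(\gamma)+\Pi(\gamma_\mC)-\e^{-1}(\tilde c-c)\cdot\big(\gamma(j_+)-\gamma_\mC(j_+)\big).
$$
This function is continuous and invariant on $\mM$, and $|\tilde\mJ-\mJ|\leq\eta/5$. Let $\tilde U(z)$ be its infimum over the elements of $\mM$ ending at $z$. It is attained in $\{\mJ\leq\bar U+\eta/2\}$, which is compact modulo translations. Since $\mM$ is open, $\tilde U$ is continuous.

If $g$ touches $\tilde U$ from below at $z$, a minimizer for $z$ is a local minimizer of $\tilde\mJ-g(\text{end})$ among all configurations. Locally, this functional is the sum of $\mA$ and of boundary terms. So the minimizer is an orbit of $H_1$, its final momentum is $\tilde c+\e\,dg(z)$, and its initial point belongs to $\mG(c,U)$.
\end{proof}

Our task is to prove that $\mM$ is pinned. We fix $\gamma_0\in\mM$ and its times $t_0,t_1,t_2$. A \textbf{chain} is a continuous path in the component of $\gamma_0$ along which $|Y|\leq\e^2$. Its \textbf{width} is the diameter of its image under $Y$. The crossing times of its members differ from $t_0$ by $o(1/\e)$. Increasing $S$, we can thus use the same $t_0$ for all of them in Lemma \ref{shape}. We set $\mI=[t_0-S/\e,t_0+S/\e]$.

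The separatrix has no conjugate points, because $\theta'$ is a positive Jacobi field of the pendulum. In view of Lemma \ref{aver}, this implies:

\medskip\noindent
$(Y)$\quad The orbits of $H_1$ near $\gamma_0$ on $\mI$ are parametrized by $Y$. The derivatives of $(q,I)(t)$ with respect to $Y$ are bounded in terms of their order and of $\e|t-t_0|$. Each member of a chain is $\mu^{49}$-close on $\mI$ to the orbit with the same $Y$.
\medskip

Let $\gamma,\tilde\gamma$ be members of a chain and let $t,\tilde t\in[t_0-2T_1,t_0+2T_1]$. For a curve $\delta$ of duration at most $10T_1$ which joins $(t,\gamma(t))$ to $(\tilde t,\tilde\gamma(\tilde t))$ modulo $\mL_0$, we set
$$
\loss(\delta)=\mathcal P(\gamma,t)+\mA(\delta)-\mathcal P(\tilde\gamma,\tilde t),\qquad\mathcal P(\gamma,t)=U(j_-,\gamma(j_-))+\mA(\gamma|_{[j_-,t]}).
$$
The loss is additive and vanishes on pieces of members of the chain. Moreover,
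\begin{equation}\label{exchange}
\loss(\delta)\geq-2\eta .
\end{equation}
To see this, follow $\gamma$ until time $t$, then $\delta$, then a translate of the end of $\tilde\gamma$, and replace the result by the configuration with the same vertices. It has the same endpoint as $\tilde\gamma$ in $\Sigma$. By Lemma \ref{shape}, its penalties differ from those of $\tilde\gamma$ by $O(\kappa T_1)$, which is less than $\eta$. So (\ref{exchange}) follows from $\tilde\gamma\in\mM$.

\section{Hyperbolic estimates}

Consider a vector field
$$
X(\varphi,J,u,s)=(\Omega+B'J,\,0,\,\lambda u,\,-\lambda s)+X_1,\qquad\|dX_1\|\leq\nu^3,
$$
on a convex domain where $|u|,|s|\leq1$. The constant $\nu$ is small in terms of $\lambda$ and $\|B'\|$. We set $S_1=(10/\lambda)\log(1/\mu)$.

\begin{lem}\label{cone}
Let $\Delta$ be the difference of two $\mu^4$-orbits of $X$ defined on $[\tau_-,\tau_+]$. Then
\begin{align}
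|\Delta u|+|\Delta s|&\leq10\nu|\Delta|+5\mu^4/\nu&&\text{on }[\tau_-+S_1,\tau_+-S_1],\label{cone1}\\
|\Delta(\tau)|&\leq C\nu^{-1}e^{C\nu(\tau_+-\tau)}\big(|\Delta(\tau_+)|+\mu^3\big)&&\text{for }\tau\geq\tau_-+S_1.\label{cone2}
\end{align}
\end{lem}

\begin{proof}
Set $D=|\Delta\varphi|+\nu^{-1}|\Delta J|+\nu^{-3}\mu^4$ and $\bar D=D+|\Delta u|+|\Delta s|$. We have
$$
|D'|\leq C\nu D+C\nu^2\bar D,\qquad|\Delta u|'\geq\lambda|\Delta u|-C\nu^3\bar D,\qquad|\Delta s|'\leq-\lambda|\Delta s|+C\nu^3\bar D.
$$
The function $g=|\Delta s|-\nu^2(D+|\Delta u|)$ thus satisfies $g'\leq-\lambda g/2$ where it is positive. For $\tau\geq\tau_-+S_1$ we get $g\leq2\mu^5$, hence $|\Delta s|\leq2\nu^2(D+|\Delta u|)$. Together with the symmetric inequality, this gives (\ref{cone1}). It also gives $(D+|\Delta u|)'\geq-C\nu(D+|\Delta u|)$, which implies (\ref{cone2}).
\end{proof}

\section{Normal form near the cylinder}

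We work in the coordinates of (\ref{local}), on the domains $D_r=\{|J|_\infty<r^2,\ |u|<r,\ |s|<r\}$. We fix a small $r_0$, so that Lemma \ref{cone} applies to $\hat H$ on $D_{r_0}$. We call \textbf{inner curves} the lifts to phase space of the following curves, translated by $\mL$ to lie near $\theta=0$: the restrictions of the members of a chain to $[t_0-2T_1,t_0-S/\e]$ and to $[t_0+S/\e,t_0+2T_1]$, and the pieces of Mather curves of duration $2T_1$. On $\{\hat H=0\}$ we have $|I_t|\leq C|I|+C\e$. So we can choose $S$ in Lemma \ref{shape} such that inner curves lie in $D_{r_0^2}$.

\begin{prop}\label{normal}
If $r_0$ is small enough in terms of $A,A'$ and $\nu$, there exist $r\leq r_0$, a harmonic $k_0$ with $|k_0|\lesssim1$, and an exact symplectic change of coordinates on $D_{r/2}$, $C^1$-close to the identity, with the following properties.
\begin{enumerate}
\item We have $\hat H=N(k_0\cdot\varphi,J,u,s)+R$, with $\|R\|_{C^1}\leq\mu^{10}$. The Hessian of $N$ is $\nu^3$-close to that of $\frac12B'J\cdot J+\lambda us$. Moreover $\partial_JN=\Omega+O(1)$ and $|k_0\cdot\partial_JN|\leq|k_0|$. If $k_0=0$, then $r<\mu$ and $\partial_{(u,s)}N$ vanishes at the origin.
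\item At slow distance more than $C\log(1/\mu)$ from its ends, each inner curve lies in $D_{2r^2}$ and satisfies $\dist(J,\Rm k_0)\lesssim\mu^5$. This constant $C$ depends only on $\lambda$.
\end{enumerate}
\end{prop}

The point is that $A'$ is arbitrary here. The hyperbolic variables do not oscillate, so we can average much further near the cylinder than along the separatrix. We first state two tools.

\begin{lem}\label{noether}
Let $\mu^{40}\leq\beta$, and let $l\in\mL_0$ be such that $|l|^2\beta$ is small. Suppose that, in exact symplectic coordinates $C^1$-close to the original ones, $\hat H$ is $\beta$-close in $C^1$ to a function invariant under the translations of $\varphi$ along $\Rm l$. Then $|l\cdot J|\leq C|l|^2\sqrt\beta$ on each piece of inner curve of slow duration at least $\mu^{-20}$ contained in the domain.
\end{lem}

\begin{proof}
Take a window of slow length $\beta^{-1/2}$, and add to $\varphi$ the affine function of $\tau$ which goes from $0$ to $\pm l$. We obtain a $C|l|\sqrt\beta$-orbit on which $|\hat H|\leq2\beta$, with the same endpoints modulo $\mL_0$. The integral of $J\,d\varphi+s\,du$ changes by the mean value of $\pm l\cdot J$. The action can decrease by at most $2\eta$, by (\ref{exchange}) or because Mather curves have zero excess. By Lemma \ref{action}, the mean value of $l\cdot J$ is $O(|l|^2\sqrt\beta)$. We conclude since $(l\cdot J)'=O(|l|\beta)$.
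\end{proof}

The second tool is the normal form lemma of P\"oschel \cite{Po}, adapted to a hyperbolic linear part. We give the monomial $J^{j_1}u^{j_2}s^{j_3}$ the weight $|j|=2|j_1|+j_2+j_3$, and set
$$
\Big\|\sum R_{k,j}e^{2\pi ik\cdot\varphi}J^{j_1}u^{j_2}s^{j_3}\Big\|_{r,\varsigma}=\sum|R_{k,j}|\,r^{|j|}e^{\varsigma|k|}.
$$
The widths $\varsigma$ will stay between two positive constants. A Hamiltonian is \textbf{$r$-reduced} if it has the form
$$
\mathrm{const}+\Omega_r\cdot J+\lambda_rus+N_r(J,u,s)+R,\qquad\|N_r\|_{r,\varsigma}\leq r^{2.9},\quad\|R\|_{r,\varsigma}\leq r^{20},
$$
where $\Omega_r,\lambda_r$ are real and $N_r$ contains only terms of weight at least $3$.

\begin{lem}\label{step}
Consider an $r$-reduced Hamiltonian with $r$ small, and set $\delta=1/\log(1/r)$. Let $\Lambda$ be a vector subspace and $K'\geq1$ an integer such that $|k\cdot\Omega_r|\geq K'\sqrt r$ for all harmonics $k\notin\Lambda$ with $|k|\leq K'$. Then an exact symplectic map, $r^{10}$-close to the identity in $C^1(D_{r/2})$, replaces $R$ by $R_\Lambda+\tilde R$, where $R_\Lambda$ has its harmonics in $\Lambda$ and
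$$
\|R_\Lambda\|_{re^{-\delta},\varsigma-\delta}\leq3r^{20},\qquad\|\tilde R\|_{re^{-\delta},\varsigma-\delta}\leq4e^{-\delta K'/2}r^{20}.
$$
\end{lem}

\begin{proof}
Write $\|\cdot\|_a$ for $\|\cdot\|_{re^{-a},\varsigma-a}$, $0\leq a\leq\delta$. One checks on monomials that
$$
\|\{g,\chi\}\|_a\leq\frac{C\|g\|_{a'}\|\chi\|_{a''}}{r^2(a-a')(a-a'')},\qquad a',a''<a .
$$
Summing the Lie series, the flow $\phi^t$ of $\chi$ satisfies $\|g\circ\phi^t\|_a\leq2\|g\|_{a'}$ for $|t|\leq1$, provided $\|\chi\|_{a'}\leq r^2(a-a')^2/C$.

Start from $R_0=R$. Split $R_i=R_i^-+R_i^+$, where $R_i^-$ collects the harmonics $k\notin\Lambda$ with $|k|\leq K'$. The bracket with $\Omega_r\cdot J+\lambda_rus$ is diagonal on monomials, with eigenvalues of modulus at least $|k\cdot\Omega_r|$. We can thus solve $\{\Omega_r\cdot J+\lambda_rus,\chi_i\}=-R_i^-$ with $\|\chi_i\|_a\leq\|R_i\|_a/(K'\sqrt r)$. The time-one flow $\phi_i^1$ of $\chi_i$ replaces $R_i$ by $R_i^++R_{i+1}$, where
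$$
R_{i+1}=\int_0^1\{N_r+R_0^++\dots+R_i^++tR_i^-,\chi_i\}\circ\phi_i^t\,dt .
$$
In the first step we increase $a$ from $0$ to $\delta/4$, and obtain
$$
\|R_1\|\leq C\delta^{-2}r^{0.4}\|R_0\|/K'\leq r^{20}/K'.
$$
We then make $K'$ steps, each of which increases $a$ by $\delta/(4K')$. The function $N_r+R_0^+$ is controlled at $a=0$, so it contributes at most $C\delta^{-2}r^{0.4}\|R_i\|$ to $\|R_{i+1}\|$. By induction, the other terms in the bracket have norm at most $Cr^{20}/K'$, and they contribute at most $C\delta^{-2}r^{17}\|R_i\|$. Hence $\|R_{i+1}\|\leq\|R_i\|/2$.

We end at $a=\delta/2$ with a remainder of norm at most $2^{-K'}r^{20}$, and with $\|\sum R_i^+\|\leq3r^{20}$. Passing to $a=\delta$ multiplies the harmonics $|k|>K'$ by at most $e^{-\delta K'/2}$. The total displacement is less than $r^{17}$ on the complex domain, and the $C^1$ bound follows from Cauchy's estimates.
\end{proof}

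\begin{proof}[Proof of Proposition \ref{normal}]
We perform non-resonant steps until we meet a resonance, in the spirit of Eliasson \cite{El}. The stages are indexed by $r=r_0,r_0^2,r_0^4,\dots$ At stage $r$, the Hamiltonian is $r$-reduced, and the inner curves, shortened at both ends, lie in $D_{r^2}$. This holds at stage $r_0$ by (\ref{local}). The total loss of width will be at most $2/\log(1/r_0)$. Each stage changes $\hat H$, as a function of the coordinates, by $O(r^{20})$ in norm, and thus changes its Hessian by $O(r^{16})$. This gives the claims on the Hessian and on $\partial_JN-\Omega$.

If $r<\mu$, we stop and take $k_0=0$. Otherwise, set $K_1=\lceil\log^3(1/r)\rceil$.

\emph{Non-resonant stage.} Suppose that $|k\cdot\Omega_r|\geq K_1\sqrt r$ for $0<|k|\leq K_1$. Lemma \ref{step} with $\Lambda=0$ leaves a function of $(J,u,s)$ and a remainder of norm less than $r^{50}$. At $J=0$, this function has a saddle point within $O(r^{19})$ of the origin. An affine symplectic change of $(u,s)$, which moves the points of the domain by $O(r^{19})$, brings the saddle to the origin and diagonalizes it. The terms of weight at least $3$ then have norm at most $2r^{2.9}$ at radius $r/2$, hence at most $16r^{5.9}$ at radius $r^2$. So the Hamiltonian is $r^2$-reduced.

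Lemma \ref{noether}, applied with $\beta=r^{40}$ to a basis of $\mL_0$, gives $|J|\leq Cr^{20}$ on the inner curves. Along them we therefore have
$$
(u,s)'=(\lambda u,-\lambda s)+O\big(\nu^3|(u,s)|+r^{20}\big).
$$
It follows that $|(u,s)|<r^4$ at slow distance $C\log(1/r)$ from the ends, and we can pass to stage $r^2$. These distances add up to at most $2C\log(1/\mu)$.

\emph{Resonant stage.} Suppose that $|k_0\cdot\Omega_r|<K_1\sqrt r$ for some $k_0$ with $0<|k_0|\leq K_1$. Whole Mather curves lie in $D_{r^2}$, where $\varphi'=\Omega_r+O(r^{0.9})$. In particular, the elements of $\partial\alpha(c)$ have zero $\theta$-component. Since $c$ is admissible, one of them has $\psi$-component $\omega_\psi$. Averaging $\varphi'$ against the corresponding measure, we find that
\begin{equation}\label{freq}
\text{the $(t,\psi)$-components of $\Omega_r$ are }\ \e^{-1}(1,\omega_\psi)+O(r^{0.9}).
\end{equation}
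We claim that Lemma \ref{step} applies with $\Lambda=\Rm k_0$ and $K'=K_2:=\lceil r^{-1/(3d)}\e^{-1/d}\rceil$. If a harmonic $k$ violates its hypothesis, then either $k_0$ or $(k_0)_xk-k_xk_0$ is a nonzero harmonic $\tilde k$ such that
$$
\tilde k_x=0,\qquad|\tilde k|\leq2K_1K_2,\qquad|\tilde k\cdot\Omega_r|\leq2K_1K_2\sqrt r .
$$
By (\ref{dio}) and (\ref{freq}), this implies $(K_1K_2)^d\geq1/(C\e\sqrt r)$, which is false for small $r$. This proves the claim. The new remainder is bounded in $C^1$ by $\exp(-K_2/(2\log(1/r)))$. This is less than $\mu^{10}$ if $r_0$ is small in terms of $A$ and $A'$, and we stop. We have $|k_0|\leq C\log^3(1/\mu)\lesssim1$ and $|k_0\cdot\partial_JN|\leq K_1\sqrt r+Cr^{0.9}|k_0|\leq|k_0|$.

After stopping, we apply Lemma \ref{noether} with $\beta=\mu^{10}$ to vectors of $\mL_0$ of length $\lesssim1$ which span $k_0^\perp$. This gives $\dist(J,\Rm k_0)\lesssim\mu^5$.
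\end{proof}

\section{Common endpoints}

Set $t_\pm=t_0\pm T_1$. A chain has a \textbf{source of accuracy $\beta$} if it has a member $\gamma^-$ with the following property. For each member $\gamma$, a curve $\delta$ with $\loss(\delta)\leq\beta$ joins $(t_-,\gamma^-(t_-))$, modulo $\mL_0$, to a point $(t,\gamma(t))$ with $t_-\leq t\leq t_0-S/\e$. We require that $\delta$ has duration at most $2T_1$ and velocity $\partial h_1(c)+O(\e)$, and that it stays in $\{|\theta|\leq Cr_0\}$. A \textbf{sink} is defined symmetrically, at time $t_+$ and near $\theta=1$. A source or a sink of a chain will also be used for its subchains.

\begin{lem}\label{merge}
Let $0<a\leq1/10$, and let $\nu$ be small enough in terms of $a$. Each chain either has a source of accuracy $\mu^{a/2}$, or contains a subchain of width at least $\mu^{3a}$ which has a source of accuracy $\mu^{1/2}$. The same holds for sinks.
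\end{lem}

\begin{proof}
We treat sources; for sinks, exchange past and future. We use the coordinates of Proposition \ref{normal}, with $\varphi$ lifted to $\Rm^{n-1}$. Set $\hat k=k_0/|k_0|$ and consider the reduced variables
$$
\zeta=(\vartheta,y,u,s),\qquad\vartheta=\hat k\cdot\varphi,\quad y=\hat k\cdot J.
$$
If $k_0=0$, there are no variables $\vartheta,y$. Let $N_0(\zeta)$ be the restriction of $N$ to $J\in\Rm k_0$, and let $X_0$ be its Hamiltonian vector field. Lemma \ref{cone} applies to $X_0$. The inequality $|\hat k\cdot\partial_JN|\leq1$ keeps $\hat k$ away from the $t$-direction, so $B'\hat k\cdot\hat k\geq1/C$. The inner curves project to $\mu^4$-orbits of $X_0$ on which $|N_0|\leq\mu^4$.

Choose $\tau_*=\e t_0-C\log(1/\mu)$ so that this description is valid from $\e t_-$ to $\tau_*+2S_1$. At time $\tau_*$, the angles $\varphi$ of the members of the chain differ by $\lesssim1$, because they nearly agree at time $t_1$ and $\varphi'=\Omega+O(1)$. Set $\rho=\mu^a$.

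In both cases below we construct $\delta$ from $\gamma^-$ to $\gamma$, together with a curve $\bar\delta$ from $\gamma$ to $\gamma^-$. By (\ref{exchange}), it suffices to bound $\loss(\delta)+\loss(\bar\delta)$. The function $U$ cancels in this sum, and so do the boundary terms produced by exact changes of coordinates. We can thus estimate it by Lemma \ref{action} with the form $J\,d\varphi+s\,du$.

\emph{First case: $|X_0(\zeta(\tau_*))|\leq\rho$ for all members.} This is always so if $k_0=0$. Let $\gamma^-$ be any member. By the estimate on the Hessian, the difference of two points $\zeta(\tau_*)$ satisfies $|\Delta(y,u,s)|\leq C(|\Delta\vartheta|+\rho)$. The values of $\vartheta$ on the chain fill an interval. We can therefore join the point of $\gamma^-$ to the point of $\gamma$ by a polygon of length $\lesssim1$, with sides at most $C\rho$, whose vertices are points of the chain. On this polygon, $|X_0|\leq C\rho$ and $|N_0|\leq C\rho^2$.

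We run along it at constant speed, in slow time $1/\rho$. We interpolate linearly the component $J_\perp$ of $J$ orthogonal to $k_0$, and we solve $\varphi_\perp'=\partial_{J_\perp}N+\rho\mathbf v$. The constant vector $\mathbf v\in k_0^\perp$ is chosen so that we arrive at the phase point of $\gamma$ modulo $\mL_0\cap k_0^\perp$; we can take $|\mathbf v|\lesssim1$. This is a $\beta$-orbit with $\beta\lesssim\rho$, on which $|\hat H|\lesssim\rho^2$. The curve $\delta$ follows $\gamma^-$ until $\tau_*$, and then the projection of this orbit. The curve $\bar\delta$ is obtained from the same polygon run backward. The two integrals of $y\,d\vartheta+s\,du$ cancel, and those of $J_\perp d\varphi$ are $\lesssim\mu^5/\rho$. The sum of the losses is thus $\lesssim\rho$, and the chain has a source of accuracy $\mu^{a/2}$.

\emph{Second case: some member $\gamma^-$ has $|X|>\rho$, where $X=X_0(\zeta^-(\tau_*))$.} Applying (\ref{cone1}) to $\zeta^-(\cdot+\rho)-\zeta^-$, we see that the $(u,s)$-component of $X$ is at most $11\nu|X|$. Let $\gamma$ be a member such that
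\begin{equation}\label{near}
|\zeta(\tau_*)-\zeta^-(\tau_*)|\leq\rho^2 .
\end{equation}
We have $\zeta'=X+O(\rho|X|)$ for $|\tau-\tau_*|\leq2\rho$. So there is a time $\tau$ in this interval at which $\Delta=\zeta(\tau)-\zeta^-(\tau_*)$ is orthogonal to $X$, and $|\Delta|\leq C\rho^2$.

We claim that $|\Delta|\leq\mu^3$. Otherwise, by (\ref{cone1}), the $(u,s)$-component of $\Delta$ is at most $11\nu|\Delta|$. The orthogonal vectors $X$ and $\Delta$ are then both close to the symplectic plane $(\vartheta,y)$. Their symplectic product, which is $\pm dN_0\cdot\Delta$, has modulus at least $\rho|\Delta|/2$. But $|N_0|\leq\mu^4$ at both points, so that $|dN_0\cdot\Delta|\leq C|\Delta|^2+2\mu^4\leq C\rho^2|\Delta|$. This proves the claim.

The phase point of $\gamma$ at time $\tau$ is therefore obtained from that of $\gamma^-$ at time $\tau_*$ by adding to $\varphi$ a vector $\mathbf v\in k_0^\perp$ with $|\mathbf v|\lesssim1$, up to an error $O(\mu^3)$. We modify the lift of $\gamma^-$ on $[\e t_-,\tau_*]$ by adding $\mathbf v$ linearly during the last $\mu^{-2}$ units of slow time, and the error during the last unit. The projection is $\delta$. We define $\bar\delta$ in the same way from $\gamma$ on $[\e t_-,\tau]$, with $-\mathbf v$. Since $|J\cdot\mathbf v|\lesssim\mu^5$, the integrals of $J\,d\varphi+s\,du$ change by $\lesssim\mu^3$. The errors of Lemma \ref{action} on the modified parts are $\lesssim\mu^2$. Hence $\loss(\delta)\leq\mu^{1/2}$.

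If (\ref{near}) holds on the whole chain, we are done. Otherwise, we take a subchain going from $\gamma^-$ to the first member for which (\ref{near}) is an equality. We apply (\ref{cone2}) to its two ends, in the coordinates of (\ref{local}), with $\tau_+=\e t_0-S$. Their distance at time $\tau_+$ is at least $\nu\rho^2\mu^{C\nu}/C-\mu^3$. By $(Y)$, the width of the subchain is at least $\mu^{3a}$ if $\nu$ is small.
\end{proof}

\section{Test functions}

We now construct trigonometric polynomials which distinguish the members of a chain, and which are negligible near the cylinder. Fix real Schwartz functions $\Phi_0$ on $\Rm^{n-1}$ and $\Phi_1$ on $\Rm$, with compactly supported Fourier transforms, such that $\Phi_0(0)=1$ and $\int\Phi_1=1$. For $1\leq i\leq n-1$, $j\geq1$, and a point $\bar Q$ with $\theta$-coordinate $\bar\theta$, we set
\begin{align*}
\Phi_{i,j}(t,q)&=\Phi_1(t)\,\Phi_0(q-t\omega_*)\,\big((q-t\omega_*)_i\big)^j,\\
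g_{\bar Q,i,j}(Q)&=K\cos^{2K}\big(2\pi(\theta-\bar\theta)\big)\sum_{l\in\mL}\Phi_{i,j}\big(K(Q-\bar Q-l)\big).
\end{align*}
By Poisson's formula, $g_{\bar Q,i,j}$ is a trigonometric polynomial of degree at most $CK$. It is bounded by $C_jK$. We take $\bar Q$ in the grid $K^{-2}\mL$, defined before the translation of $\theta$, so that it does not depend on $V$. Let $\bar Q_1$ and $\bar Q_2$ be grid points closest to $(t_1,\gamma_0(t_1))$ and $(t_2,\gamma_0(t_2))$. For these centers, $\bar\theta$ is close to $1/4$ or $3/4$, so the cosine nearly vanishes at the integers. If $r_0$ is small in terms of $A'$, we get
\begin{equation}\label{small}
|g_{\bar Q_k,i,j}|\leq C_jK(Cr_0)^{2K}\leq\mu^{30}\quad\text{where }\dist(\theta,\Zm)\leq Cr_0 .
\end{equation}

With $\alpha(c)$ held fixed, the derivative of $\mA(\gamma)$ when $V$ moves in the direction $g$ is $-\e\langle\gamma,g\rangle$, where
$$
\langle\gamma,g\rangle=\int\partial_VF\cdot g(t,\gamma(t))\,dt .
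$$
Along our curves, the weight $\partial_VF$ converges to a positive constant $F_*$.

\begin{lem}\label{rank}
Given $m$, set $M=m^{2n-2}+1$. If $A$ is large enough, independently of $A'$, $\nu$, $r_0$ and $S$, then each chain of width $\ell\geq\mu^{1/M}$ has the following property. There exist $k\in\{1,2\}$ and $i$ such that the convex hull of the vectors
$$
\big(\langle\gamma|_\mI,g_{\bar Q_k,i,j}\rangle\big)_{1\leq j\leq m}\in\Rm^m,\qquad\gamma\text{ in the chain},
$$
contains a ball of radius $\ell^M$.
\end{lem}

The width $\ell$ may be much smaller than the errors we make in computing these integrals. The errors are smooth, however, and the next lemma shows that this is enough.

\begin{lem}\label{mult}
Let $\Psi_1,\dots,\Psi_N$ be smooth functions on the unit ball of $\Rm^N$ which do not vanish at $0$, and let $M=m^N+1$. There exists $\beta>0$ with the following property. For each $i$, let $G_i$ be $\beta$-close in $C^M$ to $\Psi_i(\xi)\sum_{j=1}^m\mathbf e_{i,j}\xi_i^j$, where $\mathbf e_i\in\Rm^m$ is a unit vector. Then, on each connected subset of $\{|\xi|\leq\beta\}$ of diameter $\ell$, one of the $G_i$ oscillates by at least $\beta\ell^M$.
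\end{lem}

\begin{proof}
Otherwise, take a sequence of counterexamples with $\beta\to0$. After subtracting constants which tend to zero, we have $|G_i|\leq\beta\ell^M$ on the connected set. Along a subsequence, $G_i$ converges in $C^M$ to a function $G_i^\infty$ which divides $\xi_i^m$ near $0$. Choose $M$ points of the set with mutual distances at least $\ell/(2M)$.

Let $\mathcal K$ be Kergin's interpolation operator at these points \cite{Ke,MM}. It associates to a function a polynomial of degree less than $M$ with the same values at the points. It is given by integrals of the derivatives of order less than $M$ over simplices spanned by the points, and so it converges to the Taylor expansion at $0$.

We define a linear map on polynomials of degree less than $M$. The $M-1$ monomials which are divisible by no $\xi_i^m$ are left fixed. Each other monomial is written $gG_i^\infty$, with $g$ smooth near $0$, and is sent to $\mathcal K(gG_i)$. This map converges to the identity, so its inverse is bounded. Consequently, each polynomial $\pi$ of degree less than $M$ agrees at our $M$ points with a combination of the $M-1$ fixed monomials, up to $O(\beta\ell^M\|\pi\|)$.

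Choose a unit vector of $\Rm^M$ orthogonal to the vectors of values of these monomials. By Lagrange interpolation, it is the vector of values of a polynomial $\pi$ with $\|\pi\|\leq C\ell^{1-M}$. We obtain $1\leq C\beta\ell$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rank}]
We parametrize the orbits near $\gamma_0$ by $\xi=(\xi^1,\xi^2)=KY$, with $|\xi|\leq1$. We claim that, as functions of $\xi$ and in the $C^M$ norm,
\begin{equation}\label{xray}
\langle\gamma|_\mI,g_{\bar Q_k,i,j}\rangle=F_*\Phi_0(\xi^k)(\xi^k_i)^j+O(1/A)+o(1),\qquad j\leq m .
\end{equation}
Set $Q_0(t)=(t,\gamma_0(t))$. By $(Y)$, the term of index $l$ in the integrand and its derivatives in $\xi$ are bounded by $C_NK(1+K|Q_0(t)-\bar Q_k-l|)^{-N}$ for all $N$. The times at which $\theta\notin[1/8,7/8]$ thus contribute $o(1)$. On the remaining interval, the constants $C_N$ do not depend on $S$, and $\dot\theta\geq\e/C$. Up to $o(1)$, we need only consider those $l$ for which $t_k+l_t$ is within distance $1$ of this interval. Since the velocity is bounded, the contribution of such an $l$ is at most $C(1+K|z_l|)^{-n}$, where
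$$
z_l=Q_0(t_k+l_t)-Q_0(t_k)-l\in\{0\}\times\Rm^{n-1}.
$$

The points $z_l$ are $\e^{1/d}/C$-separated. Indeed, let $j_1$ be the absolute difference of the integers $l_t$ for two of them. If $j_1=0$, they differ by a nonzero vector of $\mL$. If $j_1\geq1$, their $\theta$-components differ by at least $\e j_1/C$, which settles the case $d=1$. For $d\geq2$, their $\psi$-components differ by at least $j_1^{-1/(d-1)}/C-C\e j_1$, by (\ref{dio}) and because $\dot\psi=\omega_\psi+O(\e)$. One of these two bounds is at least of order $\e^{1/d}$.

The points $Kz_l$ are thus $A/C$-separated, and $z_0=0$. So the terms $l\neq0$ contribute $O(1/A)$. In the term $l=0$, we set $t=t_k+\tilde t/K$. Then $K(Q-\bar Q_k)$ converges to $(\tilde t,\xi^k+\tilde t\omega_*)$ and the cosine factor converges to $1$, together with their derivatives in $\xi$. Dominated convergence gives (\ref{xray}).

On a chain, $|\xi|\leq K\e^2=o(1)$. For large $A$, Lemma \ref{mult} with $N=2n-2$ provides $(k,i)$ such that \emph{every} unit combination of the $m$ functions (\ref{xray}) oscillates by at least $\beta F_*(K\ell)^M$ on the chain. If there were no such pair, we could choose a bad combination for each $(k,i)$, and contradict that lemma. Replacing the orbits by the members of the chain causes an error $\lesssim\mu^{49}$. Finally, a convex subset of $\Rm^m$ whose width is at least $1$ in all directions contains a ball of radius $1/C_m$, and the factor $K^M$ absorbs the constants.
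\end{proof}

\section{Random potentials}\label{random}

In this section $V$ is random, and we do not translate $\theta$. The integer $K$ is the free parameter, with $\mu=e^{-A'K}$ and $T_1=\mu^{-21}$, and $\lesssim$ allows a power of $K$. The parameter $\e\geq K^{-d}$ is small, and $c$ is any class in a fixed neighborhood of $p_*$. Let $C_*$ be a bound for $|\partial h_1|+1$ on this neighborhood.

\begin{prop}\label{proba}
Let $0<a<1$, let $m\geq408n/a$ be an integer, and let $A'$ be large in terms of $a$ and $\sigma$. Almost surely, for all large $K$, there are no $\e$, $c$, test functions $g_j=g_{\bar Q,i,j}$, $1\leq j\leq m$, and family of curves $\delta$ such that:
\begin{enumerate}
\item The curves have the same endpoints modulo $\mL_0$, and these lie in $\{|\theta|\leq3\}$. They have speed at most $C_*$ and duration in $[1,9T_1]$, and $\int_\delta|g_j|\,dt\leq K^{d+2}$.
\item Their action is within $\mu^a$ of the infimum over all curves of duration at most $10T_1$ with these endpoints.
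\item The convex hull of the vectors $(\langle\delta,g_j\rangle)_{j\leq m}$ contains a ball of radius $\mu^{a/10}$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat the number $\alpha(c)$ in the definition of $\mA$ as an independent bounded parameter. We round $\e,c,\alpha$ and the two endpoints to a grid of mesh $\mu^{30}$. This changes the actions and the vectors by $\lesssim\mu^9$. Including $(\bar Q\bmod\mL,i)$, there are at most $\mu^{-101n}$ choices of rounded data. Fix one of them.

Let $\mC$ be the class of curves which satisfy the bounds of item 1 and whose endpoints lie in the given grid cells. It does not depend on $V$. The endpoints of a curve can be moved within these cells at a cost $\lesssim\mu^{30}$. Set $\hat g_j=\mu^{a/10}g_j$ and $\rho=\mu^{a/4}$. The vector $\mathbf v(\delta)=(\e\langle\delta,\hat g_j\rangle)_j$ has norm at most $1$ on $\mC$. It is enough to bound the probability of the following open set $\mathcal E$ of potentials: there are finitely many curves of $\mC$ with action less than $\inf_\mC\mA+2\mu^a$, such that the convex hull of their vectors $\mathbf v$ contains a ball of radius more than $\rho$.

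Consider a slice $V_z=V+\sum z_j\hat g_j$, $z\in[-1,1]^m$. For $\delta\in\mC$, the action is a function of $z$ with gradient $-\mathbf v(\delta)$, and with Hessian bounded by $1$. Let $V_z$ and $V_{\tilde z}$ belong to $\mathcal E$, and let $\mathbf v,\tilde{\mathbf v}$ be the vectors of almost minimizing curves for these two potentials. Using each curve as a competitor for the other, we obtain
$$
(z-\tilde z)\cdot(\mathbf v-\tilde{\mathbf v})\geq-4\mu^a-|z-\tilde z|^2 .
$$
This inequality extends to the convex hulls. The centers $o,\tilde o$ of the two balls therefore satisfy
$$
|o-\tilde o|\geq2\rho-\frac{4\mu^a}{|z-\tilde z|}-|z-\tilde z|,
$$
which is at least $\rho$ when $8\mu^a/\rho\leq|z-\tilde z|\leq\rho/2$. Divide the cube of pairs $(z,o)$ into $(C/\rho)^{2m}$ cells of diameter at most $\rho/2$. The values of $z$ which occur in one cell form a set of diameter at most $8\mu^a/\rho$. So $\mathcal E$ meets each slice in a set of measure at most $(C\mu^a/\rho^3)^m=(C\mu^{a/4})^m$.

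We now fix the coefficients of $V$ of degree larger than that of the $g_j$. The others range over a cube $[-1,1]^D$, with $D\lesssim1$. In these coordinates, the components of $\hat g_j$ are at most $C_jKe^{C\sigma K}\mu^{a/10}$, which is less than $1/(mD)$ if $A'$ is large. Each slice which meets the cube thus has its center in the cube dilated by $1+1/D$, whose volume is at most three times larger. Integrating over these centers, we find by Fubini's theorem that $\mathcal E$ has probability at most $3(C\mu^{a/4})^m$.

The sum over the rounded data is $O(\mu^n)$. This is summable in $K$, and we conclude by the Borel--Cantelli lemma.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}

We first choose the constants. Set $a_0=1$ and, for $0\leq i\leq3$,
$$
m_i=\lceil1224n/a_i\rceil,\qquad M_i=m_i^{2n-2}+1,\qquad a_{i+1}=a_i/(200M_i).
$$
These numbers depend only on $n$. We choose $A'$ so that Proposition \ref{proba} applies to the four pairs $(a_i/3,m_i)$. We fix a potential $V$ which satisfies its conclusions, and for which $Z$ has a unique and non-degenerate maximum. Almost every $V$ has these properties. We then choose, in this order,
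\begin{itemize}
\item $A$, so that Lemma \ref{rank} holds for each $m_i$,
\item $\nu$, so that Lemma \ref{merge} holds for $a_1,a_2,a_3$,
\item $r_0$, so that Proposition \ref{normal} and (\ref{small}) hold, and then $S$,
\item the arc $\Gamma$ around $p_*$ and $\e_0$, so that all our statements hold when $\e<\e_0$ and $c$ is admissible over $\Gamma$.
\end{itemize}

We claim that, for $0\leq i\leq3$,

\medskip\noindent
$(*_i)$\quad no chain of width at least $\mu^{3a_{i+1}}$ has both a source and a sink of accuracy $\mu^{a_i/2}$.
\medskip

Suppose that such a chain exists. For each member $\gamma$, we go from the source to $\gamma$, follow $\gamma$ through $\mI$, and go to the sink. These curves have common endpoints and loss at most $2\mu^{a_i/2}$. By (\ref{exchange}), they minimize the action up to $\mu^{a_i/3}$. Take the test functions given by Lemma \ref{rank} with $m=m_i$. Their integrals on $\mI$ have a convex hull which contains a ball of radius $\mu^{3a_i/200}$. By (\ref{small}), the rest of the curves contributes $O(\mu^9)$, so the full integrals still give a ball of radius $\mu^{a_i/30}$. Finally, $\int|g_j|\,dt=O(K/\e)\leq K^{d+2}$. This contradicts Proposition \ref{proba}, and proves the claim.

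Let us deduce that $\mM$ is pinned, for each $U$ and each admissible $c$. If it is not, there is a chain of width at least $\e^2\geq\mu^{3a_4}$. We apply Lemma \ref{merge} to it for sources, with $a=a_2$.

Assume first that the chain has a source of accuracy $\mu^{a_2/2}$. We apply the lemma for sinks with $a=a_3$. The first alternative contradicts $(*_3)$, and the second contradicts $(*_2)$.

Assume next that a subchain of width at least $\mu^{3a_2}$ has a source of accuracy $\mu^{1/2}$. We apply the lemma to this subchain for sinks, with $a=a_1$. The first alternative contradicts $(*_1)$, and the second contradicts $(*_0)$. So $\mM$ is pinned.

The admissible classes over $\Gamma$ form a bounded connected set. We can therefore find admissible classes $c_0,\dots,c_N$, with $c_0$ and $c_N$ over the two ends of $\Gamma$, such that $|c_{i+1}-c_i|\leq\mu^{240}$ and $N\leq\mu^{-240n}$. Starting from $U_0=0$, Lemma \ref{force} gives functions $U_1,\dots,U_N$. The set $\mG(c_0,U_0)$ is the torus $\{p=c_0\}$. The set $\mG(c_N,U_N)$ contains a point with $p=c_N$, above a minimum of $U_N$. Following this point backward, we obtain an orbit of $H_1$ which goes from $p=c_0$ to $p=c_N$ in a time at most
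$$
8TN\leq\mu^{-C}\leq\exp\big(C\e^{-1/(n-2)}\big).
$$
It stays within $C\e$ of $\Gamma$, where $H_1$ was not modified. We identify $\Gamma$ with its lift to $\{h=E\}$. The corresponding orbit of $H$ on $\{H=E\}$ has the required properties. \qed

\section{Proof of Corollary \ref{exponent}}

We apply Theorem \ref{main} with $O$ the interior of the ball of half radius. For $\varrho<|P^+-P^-|$ and small $\e$, it gives $\mT_\varrho(\e)\leq\exp(C\e^{-1/(n-2)})$. This bounds the upper limit by $1/(2(n-2))$.

For the lower limit we use the main theorem of \cite{ZZ}. Let $h$ be analytic and quasi-convex, and let $0<\beta<1/(2n+4)$. That theorem states that, for each analytic perturbation of small enough size $\varepsilon$, the orbits starting in the ball of half radius satisfy
$$
|P(t)-P(0)|<C\varepsilon^\beta\qquad\text{for }|t|<C^{-1}\exp\big(C^{-1}\varepsilon^{-(1-8\beta)/(2n-4)}\big).
$$
Here $\varepsilon$ is a constant multiple of $\e^2$. For each fixed $\varrho>0$, the lower limit is thus at least $(1-8\beta)/(2n-4)$, and $\beta$ is arbitrarily small. \qed

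\begin{small}
\begin{thebibliography}{99}

\bibitem{B02} \textsc{P. Bernard}: Connecting orbits of time dependent Lagrangian systems, \textit{Ann. Inst. Fourier} \textbf{52} (2002).

\bibitem{B08} \textsc{P. Bernard}: The dynamics of pseudographs in convex Hamiltonian systems, \textit{J. Amer. Math. Soc.} \textbf{21} (2008).

\bibitem{B10} \textsc{P. Bernard}: Large normally hyperbolic cylinders in a priori stable Hamiltonian systems, \textit{Ann. Henri Poincar\'e} \textbf{11} (2010).

\bibitem{BC} \textsc{P. Bernard, G. Contreras}: A generic property of families of Lagrangian systems, \textit{Ann. of Math.} \textbf{167} (2008).

\bibitem{BKZ} \textsc{P. Bernard, V. Kaloshin, K. Zhang}: Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders, \textit{Acta Math.} \textbf{217} (2016).

\bibitem{Be1} \textsc{U. Bessi}: An approach to Arnold's diffusion through the calculus of variations, \textit{Nonlinear Anal.} \textbf{26} (1996).

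\bibitem{Be2} \textsc{U. Bessi}: Arnold's example with three rotators, \textit{Nonlinearity} \textbf{10} (1997).

\bibitem{BM} \textsc{A. Bounemoura, J.-P. Marco}: Improved exponential stability for near-integrable quasi-convex Hamiltonians, \textit{Nonlinearity} \textbf{24} (2011).

\bibitem{Ca} \textsc{J. W. S. Cassels}: \textit{An introduction to Diophantine approximation}, Cambridge University Press (1957).

\bibitem{CL} \textsc{Q. Chen, R. de la Llave}: Analytic genericity of diffusing orbits in a priori unstable Hamiltonian systems, arXiv:2103.03847.

\bibitem{Ch} \textsc{C.-Q. Cheng}: The genericity of Arnold diffusion in nearly integrable Hamiltonian systems, arXiv:1801.02921.

\bibitem{CX} \textsc{C.-Q. Cheng, J. Xue}: Arnold diffusion in nearly integrable Hamiltonian systems of arbitrary degrees of freedom, arXiv:1503.04153.

\bibitem{CY} \textsc{C.-Q. Cheng, J. Yan}: Existence of diffusion orbits in a priori unstable Hamiltonian systems, \textit{J. Differential Geom.} \textbf{67} (2004).

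\bibitem{El} \textsc{L. H. Eliasson}: Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, \textit{Comm. Math. Phys.} \textbf{146} (1992).

\bibitem{GT} \textsc{V. Gelfreich, D. Turaev}: Arnold diffusion in a priori chaotic symplectic maps, \textit{Comm. Math. Phys.} \textbf{353} (2017).

\bibitem{HSY} \textsc{B. Hunt, T. Sauer, J. Yorke}: Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \textit{Bull. Amer. Math. Soc.} \textbf{27} (1992).

\bibitem{KZ} \textsc{V. Kaloshin, K. Zhang}: \textit{Arnold diffusion for smooth systems of two and a half degrees of freedom}, Annals of Mathematics Studies \textbf{208} (2020).

\bibitem{Ke} \textsc{P. Kergin}: A natural interpolation of $C^K$ functions, \textit{J. Approx. Theory} \textbf{29} (1980).

\bibitem{LM} \textsc{P. Lochak, J.-P. Marco}: Diffusion times and stability exponents for nearly integrable analytic systems, \textit{Cent. Eur. J. Math.} \textbf{3} (2005).

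\bibitem{LN} \textsc{P. Lochak, A. Neishtadt}: Estimates of stability time for nearly integrable systems with a quasiconvex Hamiltonian, \textit{Chaos} \textbf{2} (1992).

\bibitem{Mn} \textsc{R. Ma\~n\'e}: Generic properties and problems of minimizing measures of Lagrangian systems, \textit{Nonlinearity} \textbf{9} (1996).

\bibitem{Ma} \textsc{J.-P. Marco}: Arnold diffusion for cusp-generic nearly integrable convex systems on $\mathbb A^3$, arXiv:1602.02403.

\bibitem{MS} \textsc{J.-P. Marco, D. Sauzin}: Stability and instability for Gevrey quasi-convex near-integrable Hamiltonian systems, \textit{Publ. Math. IH\'ES} \textbf{96} (2002).

\bibitem{M91} \textsc{J. N. Mather}: Action minimizing invariant measures for positive definite Lagrangian systems, \textit{Math. Z.} \textbf{207} (1991).

\bibitem{M93} \textsc{J. N. Mather}: Variational construction of connecting orbits, \textit{Ann. Inst. Fourier} \textbf{43} (1993).

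\bibitem{MM} \textsc{C. A. Micchelli, P. Milman}: A formula for Kergin interpolation in $\Rm^k$, \textit{J. Approx. Theory} \textbf{29} (1980).

\bibitem{Ne} \textsc{N. N. Nekhoroshev}: An exponential estimate of the time of stability of nearly integrable Hamiltonian systems, \textit{Russian Math. Surveys} \textbf{32} (1977).

\bibitem{Po} \textsc{J. P\"oschel}: Nekhoroshev estimates for quasi-convex Hamiltonian systems, \textit{Math. Z.} \textbf{213} (1993).

\bibitem{Tr} \textsc{D. Treschev}: Evolution of slow variables in a priori unstable Hamiltonian systems, \textit{Nonlinearity} \textbf{17} (2004).

\bibitem{ZZ} \textsc{J. Zhang, K. Zhang}: Improved stability for analytic quasi-convex nearly integrable systems and optimal speed of Arnold diffusion, \textit{Nonlinearity} \textbf{30} (2017), arXiv:1701.06026.

\bibitem{Z} \textsc{K. Zhang}: Speed of Arnold diffusion for analytic Hamiltonian systems, \textit{Invent. Math.} \textbf{186} (2011).

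\end{thebibliography}
\end{small}
\end{document}
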